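\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{goal}{Goal and Main Results}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\git}{/\!\!/}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Prasad's conjecture for $\C/\R$]
{Real orbits on complex flag varieties and Prasad's conjecture for $\C/\R$}
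\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Prasad's conjecture on distinguished representations of Galois
pairs in the archimedean case, for every connected reductive group and
including the multiplicity formula. More generally, for a complex
reductive group $G$ and any real form $H$, we compute the dimension of
the space of $H$-invariant functionals on every standard module of $G$.
All these functionals come from complex powers of one relative
invariant, integrated over the real orbits in one Bruhat cell. It
follows that the largest multiplicity of an irreducible representation
is the number of open $H$-orbits on the flag variety.
\end{abstract}

\maketitle

\section*{Introduction}

Let $E/F$ be a quadratic extension of local fields and $\mathbf{G}$ a
quasi-split reductive group over $F$. A conjecture of Prasad
\cite[Conjecture~2]{Pr} describes the $\mathbf{G}(F)$-equivariant
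functionals on an irreducible representation of $\mathbf{G}(E)$ in terms
of base change of Langlands parameters. For generic representations it
predicts the exact multiplicity, as a sum of local degrees of the base
change map. Over $p$-adic fields, Beuzart-Plessis obtained results for
stable discrete series \cite{BP1} and the formula for unitary groups
\cite{BP2}. This paper treats $E/F=\C/\R$.

Several parts of this case are known. For $\GL_n(\R)\subset\GL_n(\C)$
the multiplicity is at most one \cite{AG}, and the distinguished generic
representations are classified \cite{Ke,PWZ}. For
$\U(p,q)\subset\GL_n(\C)$ there are lower and upper bounds, due to
Feigon, Lapid and Offen and to Aizenbud and Lapid \cite{FLO}. For
general groups, Harinck's Plancherel formula \cite{Ha} concerns almost
all tempered parameters. Glazer \cite{Gl} proved that a distinguished
representation is conjugate self-dual, and bounded its multiplicity by
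the number of all orbits on the flag variety. The parallel problem for
holomorphic involutions, van Dijk's conjecture, was solved recently
\cite{LXY,Ge}. There the multiplicity is at most one, whereas here it can
grow exponentially with the rank. As far as we know, Prasad's formula for
$\C/\R$ has not been proved before, even for unitary groups.

The difficulty lies at singular parameters, where the usual count of
orbits is too large. For instance, $\SL_2(\R)$ has three orbits on
$\mathbb{P}^1(\C)$. For the spherical principal series of $\SL_2(\C)$
with parameter zero, each of them carries an invariant functional, but
the multiplicity is two.

Our starting point is the method of Nishiyama and {\O}rsted \cite{NO}.
They divide the set where certain relative invariants do not vanish into
real orbits, labelled by signatures, and use complex powers of the
invariants as integral kernels, one for each orbit. We apply this to the
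real points of a Bruhat cell, which need not be open. We then show that,
if the cell is chosen correctly, these kernels produce \emph{all}
functionals, at singular parameters as well.

\bigskip

We now introduce the notation needed to state the results. Let $G$ be a
connected complex reductive group with a Borel subgroup $B=TN$. We write
$X^*$ and $X_*$ for the character and cocharacter lattices of $T$,
$\Delta\supset\Delta^+$ for the roots, $\rho$ for the half sum of
$\Delta^+$, and $W$ for the Weyl group. Let $\sigma$ be the conjugation
of a real algebraic form $H=G^\sigma$, chosen so that $\sigma(T)=T$.
Representations of $G$ are smooth admissible Fr\'echet representations of
moderate growth, and functionals are continuous.

For Prasad's conjecture one takes $\sigma(B)=B$, so that $H$ is
quasi-split. Its pure inner forms are the stabilizers $H_x$ for the action
$g\cdot x=gx\sigma(g)^{-1}$ of $G$ on
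\[
X=\{x\in G\mid x\sigma(x)=1\},
\]
and the set of orbits is $H^1(\R,G)$. Prasad defines a quadratic
character $\omega$ of each $H_x$ and a second quasi-split form
$H^{\mathrm{op}}$; see \S\ref{subsec:parameters}. Let $\Phi$ be the map
which restricts Langlands parameters of $H^{\mathrm{op}}$ to
$W_\C=\C^\times$. A \emph{lift} of a parameter $\phi$ of $G$ is a point
of $\Phi^{-1}(\phi)$.

Over $\C$, packets are singletons and centralizers of parameters are
connected, so the component group factors in the general conjecture are
equal to $1$. For an irreducible representation $\pi$ with parameter
$\phi$, it then reads as follows.
\begin{enumerate}
\item[(P1)] If $\Hom_{H_x}(\pi,\omega)\ne0$ for some $x$, then
$\pi^\sigma\simeq\pi^\vee$ and $\phi$ has a lift.
\item[(P2)] If $\pi$ is generic and $\phi$ has a lift, then
$\Hom_H(\pi,\omega)\neq0$.
\item[(P3)] If $\pi$ is generic, then
\[
\sum_{x\in H^1(\R,G)}\dim\Hom_{H_x}(\pi,\omega)
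=\sum_{\tilde\phi\in\Phi^{-1}(\phi)}\deg_{\tilde\phi}\Phi .
\]
\end{enumerate}

\begin{goal}
We establish the following.
\begin{enumerate}
\item For every real form $H$, every character $\eta$ of $H/H^\circ$ and
every standard module $I$, reducible or not, $\dim\Hom_H(I,\eta)$ is an
explicit number of $H$-orbits on $B\backslash G$. See
Theorem~\ref{thm:mult}.
\item The maximum of $\dim\Hom_H(\pi,\C)$ over all irreducible $\pi$ is
the number of open orbits. This is the sharp form of Glazer's bound. See
Corollary~\ref{cor:sharp}.
\item Statements (P1), (P2) and (P3) hold for every $G$. See
Theorem~\ref{thm:prasad}.
\end{enumerate}
\end{goal}

The construction of functionals by analytic continuation is older than
\cite{NO}; see \cite{BD} for open orbits on symmetric spaces and
\cite{GSS} for other orbits. Our upper bound combines Bruhat's method, as
used in \cite{FLO,Gl}, with a filtration argument of the kind familiar
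from finite multiplicity theorems \cite{vdB}. The new point is that the
two bounds meet. The reason for (P3) is that one lemma on Weyl group
invariants, Lemma~\ref{lem:inv}, controls both the multiplicity at a
singular parameter and the ramification of $\Phi$.

We make no claim about $p$-adic fields. For non-generic irreducible
representations, where (P3) predicts nothing, we obtain only an upper
bound.

\section{Elementary properties of involutions}

We collect two facts which will be used on both sides of the Langlands
correspondence.

A real structure $\xi$ on $T$ is the same thing as an involution $s$ of
$X^*$, through $(s\gamma)(t)=\overline{\gamma(\xi(t))}$. We put
$T_s=T^\xi$ and let $s$ act on $X_*$ by duality. The involution of $X^*$
attached to $\sigma$ is again written $\sigma$. The group $T_s$ is a
product of copies of $\R^\times$, $S^1$ and $\C^\times$. Let $r(s)$ be
the number of factors $S^1$ in this decomposition of the real algebraic
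torus.

\begin{lemma}\label{lem:tori}
Let $\vartheta$ be the algebraic involution of
$\hat T=X^*\otimes\C^\times$ induced by $-s$.
\begin{enumerate}
\item We have $T_s^\circ=\{t\xi(t)\mid t\in T\}$. The group $T_s$ is
generated by $T_s^\circ$ and the elements $\lambda(-1)$ with
$\lambda\in X_*^s$.
\item The group $\{t\vartheta(t)\mid t\in\hat T\}$ is the common kernel
of the characters $\lambda\in X_*^s$ of $\hat T$.
\item The groups $H^1(\langle\xi\rangle,T)$ and
$H^1(\Z/2,\hat T)$, with $\Z/2$ acting by $\vartheta$, both have order
$2^{r(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A lattice with an involution is a direct sum of copies of $(\Z,1)$,
$(\Z,-1)$ and $\Z^2$ with the interchange of coordinates. In these cases
$T_s$ is $\R^\times$, $S^1$, $\C^\times$, and $\vartheta$ is
$t\mapsto t^{-1}$, $t\mapsto t$,
$(t_1,t_2)\mapsto(t_2^{-1},t_1^{-1})$, respectively. The assertions are
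immediate in each case.
\end{proof}

The next lemma is a special case of Springer's theory of regular elements
\cite{Sp}. We include the short proof.

\begin{lemma}\label{lem:inv}
Let $W_0$ be the Weyl group of a complex reductive Lie algebra with Cartan
subalgebra $\lie t$. Let $\vartheta$ be a linear involution of $\lie t$
which normalizes $W_0$, and suppose that $\lie c=\lie t^\vartheta$
contains a regular element. Let $W'$ be the centralizer of $\vartheta$ in
$W_0$. Then $W'$ acts faithfully on $\lie c$, the ring
$\C[\lie c]^{W'}$ is polynomial, and the restriction
$\C[\lie t]^{W_0}\to\C[\lie c]^{W'}$ is onto.

Consequently $\C[\lie c]$ is free over $\C[\lie c]^{W'}$. If
$J\subset\C[\lie c]$ is the ideal generated by the restrictions of the
$W_0$-invariants without constant term, then $\C[\lie c]/J$ is the regular
representation of $W'$.
\end{lemma}

\begin{proof}
Faithfulness follows from the existence of a regular element. Choose
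homogeneous basic invariants of $W_0$ which are even or odd under
$\vartheta$. The odd ones vanish on $\lie c$. At a regular point of
$\lie c$ the map $\lie t\to\lie t/W_0$ is \'etale and
$\vartheta$-equivariant, so the number of even ones is $m=\dim\lie c$.
They define a finite surjective map $\lie c/W'\to\C^m$.

If $z$ and $wz$ are regular points of $\lie c$, then
$\vartheta w\vartheta z=wz$, and hence $w\in W'$. So the map is
birational. Since $\C^m$ is normal, it is an isomorphism. The last
assertions follow from the Chevalley--Shephard--Todd theorem.
\end{proof}

\section{$H$-orbits on the flag variety}

The material of this section is essentially known \cite{Wo,RS}. The real
form $H$ is arbitrary unless we say otherwise. It has finitely many
orbits on $B\backslash G$, and we identify them with double cosets $BgH$.

\subsection{The type of an orbit}

Put $\tau(g)=g\sigma(g)^{-1}$. Then
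\begin{equation}\label{eq:tau}
\tau(bgh)=b\,\tau(g)\,\sigma(b)^{-1}\qquad(b\in B,\ h\in H).
\end{equation}
Thus $\tau(BgH)$ lies in a single Bruhat cell $Bw\sigma(B)$. We call
$s=w\sigma\in W\sigma$ the \emph{type} of the orbit.

The real form $gHg^{-1}$ has conjugation $\xi_g=\Ad(\tau(g))\circ\sigma$.
We say that $g$ is \emph{adapted} if $\xi_g(T)=T$. Every Borel subgroup
contains a $\sigma$-stable maximal torus, so every orbit has an adapted
representative. For such $g$, the conjugation $\xi_g$ acts on $X^*$ by
$s$. In particular $s$ is an involution. Put
\[
\Delta(s)=\{\alpha\in\Delta^+\mid s\alpha\in\Delta^+\}.
\]
For a real Lie group $S$ we write $\delta_S=|\det\Ad|$, the determinant
being taken on the real Lie algebra.

\begin{lemma}\label{lem:stab}
Let $g$ be adapted of type $s$. Put $\xi=\xi_g$ and $S=B\cap gHg^{-1}$.
\begin{enumerate}
\item We have $S=T_s\,(N\cap\xi N)^\xi$, and $\delta_S=\delta_B^{1/2}$ on
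$S$.
\item The weights of $T_s$ on the complexified conormal space of the orbit
at the point $Bg$ are the restrictions of the roots in $\Delta(s)$. In
particular the orbit has real codimension $|\Delta(s)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $S=(B\cap\xi B)^\xi$ and $B\cap\xi B=T(N\cap\xi N)$. For
$t\in T_s$,
\[
\delta_S(t)=\prod_{\alpha\in\Delta(s)}|\alpha(t)|,\qquad
\delta_B^{1/2}(t)=\prod_{\alpha\in\Delta^+}|\alpha(t)|.
\]
The set $\Delta^+\setminus\Delta(s)$ is stable under $-s$, and
$|(-s\alpha)(t)|=|\alpha(t)|^{-1}$. This gives (1).

The map $Z\mapsto Z-\xi Z$ identifies the normal space
$\lie g/(\lie b+\lie g^\xi)$ with a real form of
$\lie g/(\lie b+\xi\lie b)$. The weights of the latter space are
$-\Delta(s)$, which gives (2).
\end{proof}

Let $n(s)$ be the number of orbits of type $s$, and $n_{\mathrm{op}}$ the
number of open orbits. By Lemma~\ref{lem:stab}, the open orbits are those
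whose type is the unique element of $W\sigma$ with
$\Delta(s)=\emptyset$.

\begin{lemma}\label{lem:mono}
For every involution $s\in W\sigma$ we have $n(s)\le n_{\mathrm{op}}$. If
$\sigma(B)=B$, then also $n(s)\ge1$.
\end{lemma}

\begin{proof}
Let $\alpha\in\Delta(s)$ be simple, with reflection $r_\alpha$ and minimal
parabolic subgroup $P_\alpha\supsetneq B$. Put $s'=r_\alpha s$ if
$s\alpha=\alpha$, and $s'=r_\alpha sr_\alpha$ otherwise. Then
$|\Delta(s')|$ equals $|\Delta(s)|-1$ or $|\Delta(s)|-2$. We claim that
$n(s)\le n(s')$.

Let $g$ be adapted of type $s$. The orbits in $P_\alpha gH$ correspond to
the orbits of $P_\alpha\cap gHg^{-1}$ on
$B\backslash P_\alpha=\mathbb P^1(\C)$. If $s\alpha=\alpha$, this group
acts through a subgroup of $\mathrm{PGL}_2(\R)$ containing
$\mathrm{PSL}_2(\R)$. The orbit of the base point is a circle, and the
other points have type $s'$. If $s\alpha\ne\alpha$, the elements
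$\exp(Z+\xi_gZ)$ with $Z\in\lie g_\alpha$ act transitively on the
complement of the base point. This complement contains $Br_\alpha$, which
has type $s'$. In both cases $P_\alpha gH$ contains exactly one orbit of
type $s$ and at least one of type $s'$. This proves the claim.

If $\Delta(s)\neq\emptyset$, it contains a simple root, so iteration gives
$n(s)\le n_{\mathrm{op}}$. Now let $\sigma(B)=B$, and let $s'\ne\sigma$ be
an involution in $W\sigma$. Choose a simple $\alpha$ with $s'\alpha<0$.
Then $s'$ arises as above from $s=r_\alpha s'$ if $s'\alpha=-\alpha$, and
from $s=r_\alpha s'r_\alpha$ otherwise. Iteration gives
$n(s')\ge n(\sigma)\ge1$.
\end{proof}

\begin{lemma}\label{lem:total}
Assume $\sigma(B)=B$, and let $s\in W\sigma$ be an involution. The number
of $H_x$-orbits of type $s$, summed over $x\in H^1(\R,G)$, is $2^{r(s)}$.
\end{lemma}

\begin{proof}
We may choose the representatives $x$ in the normalizer of $T$. Then the
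preceding definitions apply to $\Ad(x)\circ\sigma$, with the same coset
$W\sigma$. Write $s=w\sigma$. Since $X=\bigsqcup_xG/H_x$, we are counting
the $B$-orbits in $X\cap Bw\sigma(B)$.

Each of them meets $T\dot w$, where $\dot w$ represents $w$. By uniqueness
in the Bruhat decomposition it meets $T\dot w$ in a single $T$-orbit. By
Lemma~\ref{lem:mono} there is a point $x_0\in X\cap T\dot w$. Put
$\xi=\Ad(x_0)\circ\sigma$. Then $tx_0\in X$ if and only if $t\xi(t)=1$,
and $u\in T$ multiplies $t$ by $u\xi(u)^{-1}$. So the orbits are
parametrized by $H^1(\langle\xi\rangle,T)$, and Lemma~\ref{lem:tori}
applies.
\end{proof}

\subsection{Open orbits}\label{subsec:open}

Choose a $\sigma$-stable maximal compact subgroup $K\subset G$ and put
$K_H=K\cap H$. Let $\lie c_0$ be maximal abelian in $\lie k_H$. It
contains a regular element of $\lie g$. Its centralizer $T'$ in $G$ is a
$\sigma$-stable maximal torus, and $C=T'\cap H$ is a fundamental Cartan
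subgroup of $H$.

Let $\vartheta$ be the complex linear involution of $\lie t'$ which agrees
with $\sigma$ on $\lie t'\cap\lie k$. Its fixed space is
$\lie c=\lie c_0\otimes\C$, so we are in the situation of
Lemma~\ref{lem:inv}. The group $W'$ of that lemma contains
\[
W_H=N_H(T')/C=N_{K_H}(\lie c_0)/(C\cap K).
\]

\begin{lemma}[\cite{Wo}]\label{lem:open}
We have $n_{\mathrm{op}}=[W':W_H]$. The stabilizers of the points of open
orbits are conjugate to $C$.
\end{lemma}

\begin{proof}
A Borel subgroup $B'$ lies in an open orbit exactly when
$B'\cap\sigma B'$ is a torus. This torus has no real roots, so it is
fundamental and is $H$-conjugate to $T'$. The Borel subgroups with
$B'\cap\sigma B'=T'$ correspond to the $\vartheta$-stable positive systems,
which $W'$ permutes simply transitively. An element of $H$ which carries
one of them to another normalizes $T'$.
\end{proof}

\section{Relative invariants}

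The orbits of a given type lie over one Bruhat cell, and a single relative
invariant serves for all of them. We embed $G$ as a closed real algebraic
subset of a Euclidean space.

\begin{lemma}\label{lem:relinv}
Fix an involution $s\in W\sigma$. There are a real polynomial function
$F\ge0$ on $G$ and a positive character $\kappa$ of $B$ with the following
properties. For every double coset $\calO$ of type $s$, the function $F$
is positive on $\calO$, vanishes on $\overline\calO\setminus\calO$, and
satisfies
\[
F(bgh)=\kappa(b)F(g)\qquad(b\in B,\ g\in\calO,\ h\in H).
\]
\end{lemma}

\begin{proof}
Write $s=w\sigma$. Take an irreducible algebraic representation of $G$
with a $\sigma(B)$-highest vector $v$ of regular weight $\mu$. Let $f(x)$
be the coefficient of $\dot wv$ in the weight decomposition of $xv$. Then
\[
f(nt\dot wn')=(w\mu)(t)\qquad(n\in N,\ t\in T,\ n'\in\sigma(N)).
\]
So $f$ is a nowhere vanishing relative invariant of $B\times\sigma(B)$ on
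the cell $Bw\sigma(B)$.

If $Bw'\sigma(B)$ lies in the closure of this cell, then $w'\mu-w\mu$ is a
sum of positive roots. If $f$ does not vanish identically on
$Bw'\sigma(B)$, then $w\mu-w'\mu$ is such a sum. The two conditions
together force $w'=w$. Hence $f$ vanishes on the boundary of the cell.

Put $F=|f\circ\tau|^2$. Its relative invariance follows from
\eqref{eq:tau}. The boundary of $\calO$ consists of double cosets of
smaller dimension. By Lemma~\ref{lem:stab} these are not of type $s$, so
$\tau$ maps them into the boundary of the cell.
\end{proof}

We need the theorem of Atiyah and Bernstein--Gelfand \cite{At,BG} in the
following form.

\begin{lemma}\label{lem:cont}
Let $\calO\subset\R^n$ be a semialgebraic submanifold of dimension $d$. Let
$F$ be a polynomial which is positive on $\calO$ and vanishes on
$\overline\calO\setminus\calO$. Consider a measure
\[
D=u_0\,u_1^{c_1}\cdots u_k^{c_k}\,d\mathrm{vol}_\calO\qquad(c_i\in\C),
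\]
where the $u_i$ are continuous semialgebraic functions on $\calO$, with
$u_0$ complex valued and the others positive. Then $F^zD$ is a locally
finite measure on $\R^n$ for $\Re z\gg0$. It continues meromorphically to
$z\in\C$ as a distribution, with poles of order at most $d$.
\end{lemma}

\begin{proof}
Write $d\mathrm{vol}_\calO=\sum_Iv_I|dx_I|$, where $dx_I$ runs over the
coordinate $d$-forms and $v_I=|dx_I|/d\mathrm{vol}_\calO$. We treat one
term and absorb $v_I$ into $u_0$.

Consider the graph of $(\Re u_0,\Im u_0,u_1,\dots,u_k)$ in
$\R^n\times\mathbb P^1(\R)^{k+2}$. Its Zariski closure has dimension $d$
and is proper over $\R^n$. Take a resolution of this closure on which
these functions, $F$ and $dx_I$ are locally either zero or Laurent
monomials times units, and on which the graph is locally a union of
orthants up to measure zero. The value of $F^zD$ on a test function
becomes a finite sum of integrals
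\[
\int_{\R_{>0}^d}\psi(y,z)\prod_jy_j^{m_jz+e_j}\,dy\qquad(m_j\ge0),
\]
with $\psi$ smooth, compactly supported in $y$, and entire in $z$.

If $m_j=0$, the general point of the face $y_j=0$ maps into $\calO$. There
all the $u_i$ are finite and $u_1,\dots,u_k$ are nonzero, so $e_j\ge0$.
Hence the integrals converge for $\Re z\gg0$. Integration by parts in the
other variables gives the continuation.
\end{proof}

\section{Principal series representations}

\subsection{Standard modules}

A character of $T$ has the form $\chi(t)=t^a\bar t^{\,b}$, where
$a,b\in X^*\otimes\C$ and $a-b\in X^*$. We extend it to $B$ and put
\[
I(\chi)=\{f\in C^\infty(G)\mid
f(pg)=\chi(p)\delta_B^{1/2}(p)f(g)\ \ (p\in B)\},
\]
with $G$ acting by right translation. Let
\[
\Delta_\chi=\{\alpha\in\Delta\mid
\langle a,\alpha^\vee\rangle=\langle b,\alpha^\vee\rangle=0\}.
\]
Its Weyl group $W_\chi$ is the stabilizer of $(a,b)$ in $W$.

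We call $\chi$ \emph{standard} if $\Re(a+b)$ is dominant and $\Delta_\chi$
is spanned by simple roots. Every $W$-orbit contains a standard character.
Indeed, it suffices to make
$\Re(a+b)+\varepsilon\Im(a+b)+\varepsilon^2(a-b)$ dominant for small
$\varepsilon>0$.

We recall the classification for complex groups \cite{Du}. For standard
$\chi$, the module $I(\chi)$ has a unique irreducible quotient
$\pi(\chi)$. This gives a bijection between $W$-orbits of characters and
irreducible representations. If $\chi$ is unitary, $I(\chi)$ is
irreducible. Moreover, $\pi(\chi)$ is generic if and only if
$\pi(\chi)=I(\chi)$ \cite{Vo}.

Consider the set
\[
\Sigma_\chi=\{s\in W\sigma\mid sa=-b,\ sb=-a\}.
\]
By Lemma~\ref{lem:tori}(1), an involution $s\in W\sigma$ belongs to
$\Sigma_\chi$ exactly when $\chi$ is trivial on $T_s^\circ$. If
$\Sigma_\chi$ is not empty, it is a coset of $W_\chi$ and its elements
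preserve $\Delta_\chi$. It then contains a unique element $s_\chi$ such
that
\begin{equation}\label{eq:schi}
s_\chi(\Delta_\chi^+)=-\Delta_\chi^+,
\qquad\text{where }\Delta_\chi^+=\Delta_\chi\cap\Delta^+ .
\end{equation}
Since $s_\chi^2\in W_\chi$ preserves $\Delta_\chi^+$, the element $s_\chi$
is an involution. It specifies the Bruhat cell mentioned in the
introduction.

\subsection{The most singular parameter}

For $\chi=1$, every orbit carries an invariant functional by
Lemma~\ref{lem:stab}(1). The next lemma shows that only the open ones
count.

\begin{lemma}\label{lem:spherical}
Let $\epsilon$ be a continuous character of $H$. Then
$\dim\Hom_H(I(1),\epsilon)$ is at most the number of open $H$-orbits on
$B\backslash G$ on whose stabilizers $\epsilon$ is trivial.
\end{lemma}

\begin{proof}
We use the notation of \S\ref{subsec:open}. If $\epsilon$ is nontrivial on
$H^\circ$, it is nontrivial on $H\cap Z(G)$. This group acts trivially on
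$I(1)$, so there is no nonzero functional. We may therefore assume that
$\epsilon$ is trivial on $H^\circ$.

Let $v_0$ span the $K$-fixed line in $I(1)$. Let $V_d$ be the span of the
vectors $Z_1\cdots Z_jv_0$, with $j\le d$ and $Z_i$ in the real Lie algebra
$\lie g=\lie k\oplus i\lie k$. Since $I(1)$ is irreducible, $\bigcup V_d$
is dense. We filter $\Hom_H(I(1),\epsilon)$ by the subspaces of functionals
vanishing on $V_{d-1}$. Such a functional $\ell$ has a symbol
\[
\bar\ell\colon S^d(i\lie k)\otimes\C\to\C,\qquad
\bar\ell(Z_1\cdots Z_d)=\ell(Z_1\cdots Z_dv_0).
\]
By the Poincar\'e--Birkhoff--Witt theorem, $\bar\ell=0$ only if $\ell$
vanishes on $V_d$.

The symbol transforms under $K_H$ by $\epsilon$. It kills the multiples of
$\lie h\cap i\lie k$, because $\ell$ is $\lie h$-invariant. It also kills
the multiples of the $K$-invariants of positive degree, because their
symmetrizations act on $v_0$ by scalars.

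Use a $K$- and $\sigma$-invariant inner product to identify
$S(i\lie k)\otimes\C$ with $\C[\lie k]$. Dividing by
$\lie h\cap i\lie k=i\lie k^{-\sigma}$ then amounts to restricting
polynomials to $\lie k_H$. Therefore $\dim\Hom_H(I(1),\epsilon)$ is at most
the multiplicity of $\epsilon$ in the $K_H$-module
\[
\C[\lie k_H]\big/\,\C[\lie k]^K_+\,\C[\lie k_H].
\]
By Chevalley's restriction theorem for $K$ and for $K_H^\circ$, this is the
multiplicity of $\epsilon$ in $\C[\lie c]/J$ as a module over
$N_{K_H}(\lie c_0)$.

The group $C\cap K$ acts trivially on this module and meets every component
of $C$. So the multiplicity is zero unless $\epsilon|_C=1$. If
$\epsilon|_C=1$, it is the multiplicity of a character of $W_H$ in the
regular representation of $W'$, by Lemma~\ref{lem:inv}. This equals
$[W':W_H]$, and Lemma~\ref{lem:open} finishes the proof.
\end{proof}

\section{Invariant functionals on standard modules}

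In this section $H$ is any real form and $\eta$ is a character of
$H/H^\circ$. Write $\eta_g(p)=\eta(g^{-1}pg)$ for $p\in gHg^{-1}$. We call
$BgH$ \emph{relevant} if $\chi=\eta_g$ on $B\cap gHg^{-1}$. This does not
depend on the representative. For adapted $g$ of type $s$ it means that
$\chi=\eta_g$ on $T_s$. In particular, the type of a relevant orbit lies in
$\Sigma_\chi$.

\begin{theorem}\label{thm:mult}
Let $\chi$ be standard. If $\Sigma_\chi$ is empty, then
$\Hom_H(I(\chi),\eta)=0$. Otherwise
\[
\dim\Hom_H(I(\chi),\eta)
=\#\{\text{relevant orbits of type }s_\chi\}.
\]
\end{theorem}

The two inequalities are proved in the next two subsections.

\subsection{Kernels attached to the orbits}

The map
\[
P_\chi\varphi(g)=\int_B\varphi(pg)\,\chi(p)^{-1}\delta_B^{1/2}(p)\,d_lp
\]
sends $C_c^\infty(G)$ onto $I(\chi)$. It identifies the functionals on
$I(\chi)$ with the distributions $D$ on $G$ such that
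\begin{equation}\label{eq:equiv}
D(\varphi(p\,\cdot\,))=\chi(p)\delta_B^{-1/2}(p)\,D(\varphi)
\qquad(p\in B).
\end{equation}

Put $s=s_\chi$, and let $\calO_j=Bg_jH$, $1\le j\le m$, be the relevant
orbits of type $s$, with $g_j$ adapted. By Lemma~\ref{lem:stab}(1), the
formula
\[
D_j(\varphi)=\int_{(H\cap g_j^{-1}Bg_j)\backslash H}
P_\chi\varphi(g_jh)\,\eta(h)^{-1}\,dh
\]
defines a nonzero smooth measure on $\calO_j$. It satisfies
\eqref{eq:equiv} and is $\eta$-equivariant on the right. It may be infinite
near the boundary of $\calO_j$.

We check that $D_j$ has the form required in Lemma~\ref{lem:cont}. The
measure $D_j^0$ given by the same formula with $\chi=1$ and $\eta=1$ is
positive. It transforms under the transitive action of $B\times H$ by a
semialgebraic character, so its density is semialgebraic. At the point
$pg_jh$ we have $D_j/D_j^0=\chi(p)^{-1}\eta(h)^{-1}$. Since
$s(a+b)=-(a+b)$, we can write
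\[
\chi=\frac{\gamma}{|\gamma|}\prod_i|\gamma_i|^{c_i},
\qquad\gamma=a-b,\quad\gamma_i\in X^*,\quad s\gamma_i=-\gamma_i .
\]
Each $|\gamma_i|$ is trivial on $T_s$, so it defines a positive
semialgebraic function on $\calO_j$. The remaining factor, formed from
$\gamma/|\gamma|$ and $\eta$, is then well defined, continuous and
semialgebraic.

Take $F$ and $\kappa$ from Lemma~\ref{lem:relinv}. By
Lemma~\ref{lem:cont}, the kernels $F^zD_j$ are meromorphic families of
distributions on $G$. They are $\eta$-equivariant on the right and satisfy
\eqref{eq:equiv} with $\chi\kappa^{-z}$ in place of $\chi$. For
$\Re z\gg0$ they are linearly independent, being nonzero measures carried
by disjoint sets.

Multiplying by a power of $z$, we get families $E_1(z),\dots,E_m(z)$ which
are regular at $z=0$. Choose test functions $\varphi_i$ such that
$\det(E_j(z)(\varphi_i))$ is not identically zero. If there is a relation
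$\sum c_jE_j(0)=0$ with $c_k\ne0$, replace $E_k$ by
$z^{-1}\sum c_jE_j$. This preserves regularity and equivariance, and lowers
the order of vanishing of the determinant at $0$. After finitely many
steps the $E_j(0)$ are linearly independent. Hence
\[
\dim\Hom_H(I(\chi),\eta)\ge m .
\]

\subsection{The upper bound}

View $I(\chi)$ as the space of smooth sections of a line bundle
$\mathcal L$ on $B\backslash G$. Let $Q=LU\supset B$ be the parabolic
subgroup whose Levi factor $L\supset T$ has root system $\Delta_\chi$. The
sets $Y=B\backslash QgH$ form a finite stratification of $B\backslash G$ by
$H$-stable submanifolds.

Let $\mathcal E(Y,k)$ be the space of $\eta$-equivariant functionals on
$C_c^\infty(Y,\mathcal L\otimes S^kN_Y^*)$, where $N_Y^*$ is the
complexified conormal bundle. Filtering distributions by support and by
transversal order, we obtain
\begin{equation}\label{eq:bruhat}
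\dim\Hom_H(I(\chi),\eta)\le\sum_Y\sum_{k\ge0}\dim\mathcal E(Y,k).
\end{equation}
For this filtration, and for Frobenius reciprocity as used below, see
\cite[\S2.5]{AG}.

\begin{lemma}\label{lem:noderiv}
If $\mathcal E(Y,k)\ne0$, then $k=0$ and $Y$ contains a relevant orbit.
\end{lemma}

\begin{proof}
Filter once more, by the $H$-orbits in $Y$. For some orbit $\calO\subset Y$
and some $j\ge0$ there is a nonzero $\eta$-equivariant functional on
\[
C_c^\infty(\calO,\ \mathcal L\otimes S^kN_Y^*\otimes S^jN^*_{\calO/Y}).
\]
Let $g$ be an adapted representative of $\calO$, of type $s$. The bundles
$N_Y^*|_\calO$ and $N^*_{\calO/Y}$ are a subbundle and a quotient of the
conormal bundle of $\calO$. By Frobenius reciprocity and
Lemma~\ref{lem:stab}, there is a sum $\beta$ of $k+j$ roots in $\Delta(s)$
such that
\begin{equation}\label{eq:weight}
\chi(t)\beta(t)=\eta_g(t)\qquad(t\in T_s).
\end{equation}

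Put $\nu=\Re(a+b)$. Taking absolute values on the split part of $T_s$, we
get $(1+s)(\nu+\beta)=0$. Pair this with $\beta$, using an inner product
invariant under $W$ and $\sigma$:
\[
(\nu,\beta)+(\nu,s\beta)+\tfrac12\|\beta+s\beta\|^2=0 .
\]
Both $\beta$ and $s\beta$ are sums of $k+j$ positive roots, and $\nu$ is
dominant. So all three terms are nonnegative, and $\beta+s\beta=0$. This
forces $k+j=0$. Now \eqref{eq:weight} says that $\calO$ is relevant.
\end{proof}

This settles the case $\Sigma_\chi=\emptyset$. In general, let $Y$ contain
a relevant orbit, with adapted representative $g$ of type
$s\in\Sigma_\chi$. Put $\xi=\xi_g$. Since $s$ preserves $\Delta_\chi$, the
conjugation $\xi$ preserves $L$, and
\[
R:=Q\cap gHg^{-1}=L^\xi\,(U\cap\xi U)^\xi .
\]
The roots $\alpha$ of $U$ for which $s\alpha$ is not a root of $U$ are
permuted by $-s$. As in Lemma~\ref{lem:stab}, it follows that
$\delta_R=\delta_Q^{1/2}$ on $T_s$. The same then holds on $L^\xi$, because
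a positive character of $L^\xi$ is determined by its restriction to a
Cartan subgroup.

The character $\chi$ is trivial on the images of the coroots of $L$, so it
extends to a character $\chi_L$ of $L$. The principal series of $L$ with
parameter $\chi$ is therefore $\chi_L\otimes I_L(1)$. The manifold $Y$ is a
homogeneous bundle over $R\backslash gHg^{-1}$ with fibre
$B\backslash Q=(B\cap L)\backslash L$. Frobenius reciprocity gives an
embedding
\[
\mathcal E(Y,0)\hookrightarrow
\Hom_{L^\xi}\bigl(I_L(1),\ \eta_g\chi_L^{-1}\bigr).
\]

We apply Lemma~\ref{lem:spherical} to $(L,L^\xi)$. It bounds
$\dim\mathcal E(Y,0)$ by the number of open $L^\xi$-orbits in the fibre on
whose stabilizers $\chi_L=\eta_g$. Let $l\in L$ be an adapted
representative of such an orbit. Then $lg$ is adapted for $H$. Its type
lies in $W_\chi s=\Sigma_\chi$, and it sends $\Delta_\chi^+$ to
$-\Delta_\chi^+$ because the orbit is open in the fibre. By
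\eqref{eq:schi}, this type is $s_\chi$. The condition on the stabilizer
says that $BlgH$ is relevant.

Since $U$ acts trivially on the fibre, different $L^\xi$-orbits give
different $H$-orbits in $Y$. Thus $\dim\mathcal E(Y,0)$ is at most the
number of relevant orbits of type $s_\chi$ in $Y$. Summing over $Y$ in
\eqref{eq:bruhat} completes the proof of Theorem~\ref{thm:mult}. \qed

\subsection{Irreducible representations}

\begin{corollary}\label{cor:sharp}
For every real form $H$, every character $\eta$ of $H/H^\circ$ and every
irreducible representation $\pi$ of $G$,
\[
\dim\Hom_H(\pi,\eta)\le n_{\mathrm{op}}=[W':W_H].
\]
Equality holds for $\pi=I(1)$ and $\eta=1$.
\end{corollary}

\begin{proof}
The representation $\pi$ is a quotient of a standard module, so the bound
follows from Theorem~\ref{thm:mult} and Lemma~\ref{lem:mono}. For $\chi=1$
and $\eta=1$ all orbits are relevant, and $s_\chi$ is the type of the open
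ones.
\end{proof}

\section{Base change and Prasad's conjecture}

From now on $\sigma(B)=B$.

\subsection{Parameters}\label{subsec:parameters}

Let $\hat G\supset\hat B\supset\hat T$ be the pinned dual group, so that
$X^*$ is the cocharacter lattice of $\hat T$. The Weil group is
$W_\R=\C^\times\sqcup j\C^\times$, with $j^2=-1$ and $jzj^{-1}=\bar z$.

Prasad's character $\omega$ of $H_x$ is attached to the cocycle
$W_\R\to Z(\hat G)$ which is trivial on $\C^\times$ and sends $j$ to
$(2\rho)(-1)$. It is quadratic, and for every real cocharacter $\lambda$ of
a maximal torus of $H_x$ it satisfies
\begin{equation}\label{eq:omega}
\omega(\lambda(-1))=(-1)^{\langle2\rho,\lambda\rangle}.
\end{equation}
The parity does not depend on the choice of positive roots.

The form $H^{\mathrm{op}}$ is the twist of $H$ by the Chevalley involution.
Its $L$-group is $\hat G\rtimes\{1,\hat\delta\}$, where $\hat\delta$ acts
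by the pinned automorphism which induces $-w_0\sigma$ on $X^*$. Here $w_0$
is the longest element of $W$.

The parameter of $\pi(\chi)$ is $\phi(z)=z^a\bar z^{\,b}\in\hat T$. Its
centralizer $\hat L$ is the connected Levi subgroup with coroots
$\Delta_\chi$. A lift of $\phi$ is determined by the image $y$ of $j$. So
the lifts are the $\hat L$-conjugacy classes of elements
$y\in\hat G\hat\delta$ with
\begin{equation}\label{eq:lift}
\Ad(y)a=b,\qquad\Ad(y)b=a,\qquad y^2=(a-b)(-1).
\end{equation}

Each Weil group is the product of a compact group and $\R_{>0}$, and
homomorphisms from compact groups are rigid. Thus each component of a
space of parameters has the form $\Lie(M)\git M$, where $M$ is the
centralizer in $\hat G$ of the image of the compact factor. On components,
$\Phi$ is induced by inclusions of such centralizers. By Luna's slice
theorem, the germ of $\Phi$ at the lift $y$ is the germ at the origin of
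\begin{equation}\label{eq:local}
\hat{\lie l}^{\,y}\git\hat L^y\longrightarrow\hat{\lie l}\git\hat L .
\end{equation}
We define $\deg_y\Phi$ as the length of the fibre at this point. The proof
below shows that it is also the local degree of $\Phi$ onto its image, so
the two usual meanings of the degree agree.

\subsection{Counting the lifts}

Consider the following condition on $\chi$:
\begin{equation}\label{eq:star}
\Sigma_\chi\ne\emptyset,\quad\text{and}\quad
\langle a-b-2\rho,\lambda\rangle\in2\Z\ \text{ for all }
\lambda\in X_*^{s_\chi}.
\end{equation}
The description of conjugacy classes by Weyl group orbits in the next proof
follows a well-known pattern in real Galois cohomology \cite{AT}.

\begin{lemma}\label{lem:lifts}
The parameter $\phi$ has a lift if and only if \eqref{eq:star} holds. In
that case
\[
\sum_{\tilde\phi\in\Phi^{-1}(\phi)}\deg_{\tilde\phi}\Phi=2^{r(s_\chi)} .
\]
\end{lemma}

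\begin{proof}
An element $y$ as in \eqref{eq:lift} acts on $\hat L$ by an involution,
since $y^2=\phi(-1)$ is central in $\hat L$. It therefore preserves a Borel
subgroup of $\hat L$ together with a maximal torus in it
\cite[Theorem~7.5]{St}. After conjugation in $\hat L$, these are
$\hat B\cap\hat L$ and $\hat T$. Then $y$ acts on $X^*$ by an element of
$W\hat\delta=-W\sigma$ which interchanges $a$ and $b$ and preserves
$\Delta_\chi^+$. Hence $\Sigma_\chi\neq\emptyset$, and this element is
$-s_\chi$.

So we may assume that $\Sigma_\chi\ne\emptyset$. Put $s=s_\chi$ and
$\vartheta=-s$. Let $\mathcal Y$ be the set of $\hat T$-conjugacy classes
of solutions of \eqref{eq:lift} which normalize $\hat T$ and act on it by
$\vartheta$. We have just seen that every lift is represented in
$\mathcal Y$.

\emph{The size of $\mathcal Y$.}
Write $\vartheta=v\hat\delta$ with $v\in W$, and let $n_v\in\hat G$ be the
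Tits representative of $v$. Since $\vartheta^2=1$, we have
$\hat\delta(n_v)=n_{v^{-1}}$. The multiplication rule for Tits
representatives \cite[Lemma~2.1.A]{LS} gives
\[
(n_v\hat\delta)^2=n_vn_{v^{-1}}=(\rho-v\rho)(-1)=(\rho+s\rho)(-1).
\]
Thus $y=tn_v\hat\delta$, with $t\in\hat T$, solves \eqref{eq:lift} if and
only if
\[
t\,\vartheta(t)=(a-b-\rho-s\rho)(-1).
\]
For $\lambda\in X_*^s$ we have
$\langle\rho+s\rho,\lambda\rangle=\langle2\rho,\lambda\rangle$. By
Lemma~\ref{lem:tori}(2), the equation is solvable exactly when
\eqref{eq:star} holds. Conjugation by $u\in\hat T$ multiplies $t$ by
$u\vartheta(u)^{-1}$. So a nonempty $\mathcal Y$ is a torsor under
$H^1(\Z/2,\hat T)$, and $|\mathcal Y|=2^{r(s)}$ by
Lemma~\ref{lem:tori}(3).

\emph{Lifts as orbits in $\mathcal Y$.}
Let $W'$ now denote the centralizer of $\vartheta$ in $W_\chi$. It acts on
$\mathcal Y$ by conjugation. The space
$\lie c=\hat{\lie t}^{\,\vartheta}$ contains the sum of $\Delta_\chi^+$,
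which is regular in $\hat{\lie l}$. Hence the centralizer of $\lie c$ in
$\hat L$ is $\hat T$, and $\lie c$ is a Cartan subalgebra of
$\hat{\lie l}^{\,y}$ for each $y$ representing a point of $\mathcal Y$.

Suppose that $y$ and $y'=lyl^{-1}$, with $l\in\hat L$, both represent
points of $\mathcal Y$. By the conjugacy of Cartan subalgebras of
$\hat{\lie l}^{\,y'}$, we may assume that $l$ normalizes $\lie c$. Then $l$
normalizes $\hat T$ and its class lies in $W'$. So the lifts are exactly
the $W'$-orbits in $\mathcal Y$. The stabilizer of the class of $y$ is the
image $W_y$ of $N_{\hat L^y}(\lie c)$ in $W'$.

\emph{The degrees.}
By Chevalley's restriction theorem, \eqref{eq:local} is the composite
\[
\lie c/W_y\longrightarrow\lie c/W'\longrightarrow\hat{\lie t}/W_\chi .
\]
By Lemma~\ref{lem:inv}, the second map is a closed embedding, and the first
is flat of degree $[W':W_y]$. The origin is the only point over the origin.
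Therefore $\deg_y\Phi=[W':W_y]$, which is the size of the corresponding
orbit in $\mathcal Y$. The sum of the degrees is thus $|\mathcal Y|$.
\end{proof}

\begin{theorem}\label{thm:prasad}
Let $H$ be a quasi-split real form of a connected complex reductive group
$G$. For every standard character $\chi$, with parameter $\phi$,
\begin{equation}\label{eq:main}
\sum_{x\in H^1(\R,G)}\dim\Hom_{H_x}(I(\chi),\omega)
=\sum_{\tilde\phi\in\Phi^{-1}(\phi)}\deg_{\tilde\phi}\Phi .
\end{equation}
Both sides equal $2^{r(s_\chi)}$ if \eqref{eq:star} holds, and both vanish
otherwise. In the first case $\Hom_H(I(\chi),\omega)\ne0$. In particular,
statements \textup{(P1)}, \textup{(P2)} and \textup{(P3)} are true.
\end{theorem}

\begin{proof}
If $\Sigma_\chi$ is empty, both sides vanish by Theorem~\ref{thm:mult} and
Lemma~\ref{lem:lifts}. Otherwise put $s=s_\chi$, and consider an orbit of
type $s$ for any $H_x$, with adapted representative $g$. Both $\chi$ and
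$\omega_g$ are trivial on $T_s^\circ$. For $\lambda\in X_*^s$ we have
$\chi(\lambda(-1))=(-1)^{\langle a-b,\lambda\rangle}$. By
Lemma~\ref{lem:tori}(1) and \eqref{eq:omega}, the orbit is relevant if and
only if \eqref{eq:star} holds.

Theorem~\ref{thm:mult} and Lemma~\ref{lem:total} now evaluate the left side
of \eqref{eq:main}, and Lemma~\ref{lem:lifts} evaluates the right side. If
\eqref{eq:star} holds, the term for $H$ itself is $n(s)$, which is positive
by Lemma~\ref{lem:mono}.

A generic irreducible representation equals its standard module, so (P2)
and (P3) follow. A nonzero functional on $\pi(\chi)$ pulls back to
$I(\chi)$, so it forces \eqref{eq:star} and the existence of a lift.
Finally, $\Sigma_\chi\neq\emptyset$ says that $\chi\circ\sigma$ and
$\chi^{-1}$ are $W$-conjugate, that is,
$\pi(\chi)^\sigma\simeq\pi(\chi)^\vee$. This gives (P1).
\end{proof}

\subsection{Classical groups}

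We finish by making the result explicit in three cases. Write
$\chi=(\chi_1,\dots,\chi_n)$ for a standard character, and let $r$ be the
number of $\chi_i$ which are trivial on $S^1$.

\emph{$G=\GL_n(\C)$ and $H=\U(p,q)$.}
Here $\omega=1$. The set $\Sigma_\chi$ is nonempty exactly when the
multiset of the $\chi_i$ is stable under $\chi_i(z)\mapsto\chi_i(\bar z)$.
In that case $-s_\chi$ is a permutation with $r$ fixed points and
$k=(n-r)/2$ transpositions, and $T_{s_\chi}$ is connected. The orbits of
this type are represented by monomial Hermitian matrices. Each
transposition contributes signature $(1,1)$, and each fixed point
contributes a sign. Therefore
\[
\dim\Hom_{\U(p,q)}(I(\chi),\C)=\binom{r}{p-k}.
\]
The sum over all signatures is $2^r$. This is the archimedean counterpart
of the formula in \cite{BP2}.

\emph{$G=\Sp_{2n}(\C)$ and $H=\Sp_{2n}(\R)$.}
Here $\omega=1$ and $H^1(\R,G)$ is trivial. The signed permutation
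$-s_\chi$ fixes exactly those basis vectors $e_i$ for which $\chi_i$ is
trivial on $S^1$. So the multiplicity of $I(\chi)$ is $2^r$ if
\eqref{eq:star} holds, and is zero otherwise.

\emph{$G=\GL_n(\C)$ and $H=\GL_n(\R)$.}
Now $s_\chi$ is a permutation, so $r(s_\chi)=0$ and there is one orbit of
this type. Take $\eta=1$ in Theorem~\ref{thm:mult}. We find that $I(\chi)$
is distinguished, with multiplicity one, exactly when two conditions hold:
the multiset of the $\chi_i$ is stable under
$\chi_i(z)\mapsto\chi_i(\bar z)^{-1}$, and every $\chi_i$ which restricts
to the sign character of $\R^\times$ occurs an even number of times. For
generic representations this recovers the classification in \cite{Ke,PWZ}.

\end{document}
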